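\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\bn}{\overline\nabla}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{Per}

\title{The Bernstein Problem for Constant Mean Curvature Hypersurfaces in $\HH^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We solve the Bernstein problem in $\HH^n$ at the mean curvature $n-1$ of the horospheres. Entire graphs with this mean curvature are necessarily horospheres if and only if $n\leq4$, and the same holds for foliations with properly embedded leaves. For minimizing hypersurfaces, rigidity fails as soon as $n\geq4$: every compact subset of the sphere at infinity of upper Minkowski dimension less than $(n-3)/2$ bounds a smooth connected minimizer. These minimizers can be taken arbitrarily far from the convex hull of the set, and for this property the exponent is sharp.
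\end{abstract}
\maketitle

\section{Introduction}
Our main result determines the critical dimension for Bernstein's theorem in hyperbolic space.

\begin{theorem}\label{thm:main}
For $n\geq3$ the following are equivalent.
\begin{enumerate}
\item Every entire graph in $\HH^n$ with constant mean curvature $n-1$ is a horosphere.
\item Every smooth foliation of $\HH^n$ by properly embedded hypersurfaces with constant mean curvature $n-1$ is a foliation by horospheres.
\item $n\leq4$.
\end{enumerate}
\end{theorem}

The mean curvature is the trace $H=\dv_\Sigma N$ of the shape operator $A$. An \textit{entire graph} means an entire Killing graph: there is a one-parameter group of isometries $\varphi_\tau$ such that $(p,\tau)\mapsto\varphi_\tau(p)$ is a diffeomorphism $\Sigma\times\RR\to\HH^n$. The translates of an entire graph form a foliation as in (2).

A set $E\subset\HH^n$ of locally finite perimeter is \textit{minimizing} if, for every bounded open $U$, it minimizes
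\[
\cA(F;U):=\Per(F;U)-(n-1)|F\cap U|
\]
among the sets $F$ with $F\triangle E\Subset U$. If $\Sigma=\partial E$ is smooth, it then has $H=n-1$ and is \textit{strongly stable}:
\begin{equation}\label{eq:stab}
\int_\Sigma|\mathring A|^2f^2\leq\int_\Sigma|\nabla f|^2\qquad\text{for all }f\in C_c^\infty(\Sigma),
\end{equation}
where $\mathring A=A-I$ is the trace-free part of $A$. Horoballs are minimizing. Our second result produces many other minimizers, with prescribed ideal boundary $\partial_\infty E$.

\begin{theorem}\label{thm:plateau}
Let $n\geq4$ and $T>0$. Let $\Lambda\subsetneq S^{n-1}=\partial_\infty\HH^n$ be a compact set with at least two points, and let $\cC_T$ be the $T$-neighborhood of its convex hull $\cC$.
\begin{enumerate}
\item[(a)] If $\Lambda$ has upper Minkowski dimension less than $\frac{n-3}2$, there is a minimizing open set $E\supset\cC_T$ with $\partial_\infty E=\Lambda$. Its boundary is a smooth properly embedded hypersurface, has ideal boundary $\Lambda$, and is homeomorphic to $S^{n-1}\setminus\Lambda$.
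\item[(b)] Conversely, let $E\supset\cC_T$ be an open set with $\partial_\infty E=\Lambda$, whose boundary is smooth, connected, and has $H=n-1$ for the outer normal. Then
\[
\dim_{\mathcal H}\Lambda\leq\frac{n-1}{2\tanh^2T}-1 .
\]
In particular, if such a set exists for every $T$, then $\dim_{\mathcal H}\Lambda\leq\frac{n-3}2$.
\end{enumerate}
\end{theorem}

These results are motivated by the Euclidean Bernstein problem, which asks for flatness under any of four hypotheses. Complete two-sided stable minimal hypersurfaces in $\RR^n$ are flat exactly when $n\leq7$; see \cite{CL}, the recent preprint \cite{HLW}, and their references. Area-minimizing ones are flat exactly when $n\leq7$, and entire graphs exactly when $n\leq8$ \cite{DG,Simons,BDG}. Foliations by properly embedded minimal hypersurfaces are flat for $n\leq7$ and need not be for $n\geq9$. The critical case $n=8$ is a problem of Solomon \cite{Solomon}; see \cite{SS} for recent work.

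In $\HH^n$ the role of the hyperplanes is played by the horospheres. By a theorem of da Silveira \cite{daS}, they are the only complete strongly stable surfaces with $H=2$ in $\HH^3$. Chodosh \cite{Chodosh} asked whether this persists in higher dimensions. Gaia, Mazzeo and Miranda \cite{GMM} and, independently, Wang \cite{Wang1} showed that it fails for every $n\geq4$. Stability is the weakest of the four hypotheses, so this leaves the following question:
\[
\textit{In which dimensions do the classical, stronger hypotheses characterize the horospheres?}
\]
Theorems \ref{thm:main} and \ref{thm:plateau} give the answer. The table lists the ambient dimensions in which rigidity holds.
\[
\begin{array}{l|cccc}
&\text{stable}&\text{minimizing}&\text{foliations}&\text{entire graphs}\\\hline
\RR^n,\ H=0&n\leq7&n\leq7&n\leq7\ (n=8?)&n\leq8\\
\HH^n,\ H=n-1&n\leq3&n\leq3&n\leq4&n\leq4
\end{array}
\]
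As in Euclidean space, graphs gain exactly one dimension over minimizers. In $\HH^n$ the analogue of Solomon's problem has an affirmative answer in the critical dimension.

\begin{remark}
Leaves of the foliations in Theorem \ref{thm:main} are minimizing. By Theorem \ref{thm:plateau} this does not explain the rigidity in $\HH^4$, where there are smooth connected minimizers with any finite number of ends, or with a Cantor set of ends.
\end{remark}

\begin{remark}
Three matters are left open. We do not treat foliations with non-proper leaves, although properness is automatic for real-analytic foliations by Haefliger's theorem \cite{Haefliger}. We do not decide what happens in Theorem \ref{thm:plateau} at the borderline dimension. Finally, all our results concern $H=n-1$, and we do not determine the threshold $H^n_*$ of \cite{GMM} for stable hypersurfaces with $H>n-1$.
\end{remark}

\subsection{Idea of the proof}
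The graphs in dimension $n\geq5$ come from an ordinary differential equation. The main work in Theorem \ref{thm:main} is the rigidity in $\HH^4$, which has three steps.

First, $\cosh r$ is strictly subharmonic on each leaf, where $r$ is the distance from a point. Hence a compact piece of a leaf stays in any ball containing its boundary. This rules out vanishing cycles, and shows that every closed surface in a leaf bounds. Second, the level sets of the Green's function of a leaf are therefore connected. The Gauss--Bonnet theorem and stability then bound their Willmore energy on average. The foliation also forces the leaf to have finite Euclidean volume in the ball model. Together, these facts show that a sequence of level sets shrinks to one point at infinity. Third, we compare the foliation with its mirror images and conclude that the leaf is a horosphere centered at that point.

For Theorem \ref{thm:plateau} we use the Busemann functions $b_\xi$. On every hypersurface with $H=n-1$, the function $e^{-sb_\xi}$ is superharmonic when $0\leq s\leq\frac{n-3}{2}$. Sums of these functions give outer barriers, and maxima give inner ones. We minimize between the two, and obtain regularity in every dimension from a reflection argument.

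\subsection{Related literature}
Foliations of space forms by hypersurfaces of constant mean curvature were studied by Barbosa, Gomes and Silveira \cite{BGS} and by Meeks, P\'erez and Ros \cite{MPR}. Do Carmo and Lawson \cite{dCL} proved, by Alexandrov reflection, that a properly embedded hypersurface of constant mean curvature with a single ideal point is a horosphere. Our Lemma \ref{lem:reflect} is a variant of their argument which needs no control of the full ideal boundary. For $H>n-1$, see the rigidity theorems of Hong \cite{Hong} and Wang \cite{Wang2}.

For $|H|<n-1$, minimizers and entire graphs abound, since the asymptotic Plateau problem is solvable for boundaries of codimension one \cite{Anderson,Tonegawa,GS,Cos,RT}. At $H=n-1$, the examples of \cite{GMM} are invariant under Schottky groups whose limit sets have dimension near $\frac{n-3}2$, and those of \cite{Wang1} are rotational. In \cite{GMM} this exponent enters through \cite{Nayatani,MP}. It is the exponent of Schoen and Yau \cite{SY} for conformally flat metrics of nonnegative scalar curvature, and Theorem \ref{thm:plateau}(b) is an analogue of their estimate. Theorem \ref{thm:plateau}(a) requires no symmetry.

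Several of our tools are borrowed. The Green's function estimate adapts the method of Chodosh and Li \cite{CL}, which builds on Stern \cite{Stern} and Munteanu--Wang \cite{MW}. Vanishing cycles go back to Novikov \cite{Novikov}, and equivariant reduction in $\HH^n$ was used by Hsiang \cite{Hsiang}.

\section{Technical setup}
Throughout, $m=n-1$ and $\sigma=\frac{n-3}2$. We write $\bn$ for the ambient connection and use the standard calculus of sets of finite perimeter \cite{Maggi}.

\subsection{Linear functions and calibrations}
In the hyperboloid model, a nonzero vector $a$ in the closed future cone defines a positive function $x_a(p)=-\langle p,a\rangle$. It satisfies $\bn^2x_a=x_ag$ and $|\bn x_a|^2=x_a^2+\langle a,a\rangle$. Fix an origin $o$ and let $r=d(o,\cdot)$, so that $x_o=\cosh r$. The null vector $(1,\xi)$, with $\xi\in S^m$, gives
\begin{equation}\label{eq:xxi}
x_\xi(p)=\cosh r-\sinh r\cos\phi=e^{-r}+(1-\cos\phi)\sinh r,
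\end{equation}
where $\phi$ is the angle at $o$ between $p$ and $\xi$. The Busemann function $b_\xi=\log x_\xi$ has unit gradient, pointing away from $\xi$, and $\dv\bn b_\xi=m$.

For a unit vector $N$, put $L_Nu=\operatorname{tr}_{N^\perp}\bn^2u-mN(u)$. On a hypersurface with normal $N$ and $H=m$, this is the Laplacian of the restriction of $u$. With $\theta_a=N(x_a)/x_a\in[-1,1]$, we have
\begin{equation}\label{eq:lap}
L_Nx_a=m(1-\theta_a)x_a,\qquad
|\nabla\log x_a|^2=1-\theta_a^2+\langle a,a\rangle x_a^{-2},
\end{equation}
where $\nabla$ is the gradient along $N^\perp$. By the chain rule,
\begin{equation}\label{eq:power}
L_Nx_\xi^{-s}=-s\,x_\xi^{-s}(1-\theta_\xi)\bigl(m-(s+1)(1+\theta_\xi)\bigr).
\end{equation}
Since $2(\sigma+1)=m$, it follows that $L_Nx_\xi^{-\sigma}\leq0$ for every $N$. Also $|\theta_o|<1$, so $x_o$ is strictly subharmonic on every hypersurface with $H=m$. In particular, no such hypersurface is closed.

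\begin{lemma}\label{lem:calib}
Let $V$ be a smooth domain, $F$ a set of locally finite perimeter, $U$ a bounded open set, and $X$ a smooth unit vector field equal to the outer normal along $\partial V$.
\begin{enumerate}
\item If $X$ is defined outside $V$ with $\dv X\geq m$, and $F\setminus V\Subset U$, then $\cA(F\cap V;U)\leq\cA(F;U)$.
\item If $X$ is defined in $V$ with $\dv X\leq m$, and $V\setminus F\Subset U$, then $\cA(F\cup V;U)\leq\cA(F;U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The divergence theorem gives $\Per(F;U)-\Per(F\cap V;U)\geq\int_{F\setminus V}\dv X$ in the first case, and $\Per(F\cup V;U)-\Per(F;U)\leq\int_{V\setminus F}\dv X$ in the second.
\end{proof}

\subsection{Foliations}
Let $\cF$ be a smooth foliation of $\HH^n$ by properly embedded hypersurfaces with mean curvature $m$. The mean curvature vector determines a smooth unit normal field $N$ on $\HH^n$ with $\dv N=m$. Each leaf $\Sigma$ separates $\HH^n$, and we let $E$ be the side out of which $N$ points. A positively transverse curve meets $\Sigma$ at most once, so $\cF$ has no holonomy.

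\begin{lemma}\label{lem:leaf}
The set $E$ is minimizing, $\Sigma$ is strongly stable, and $\int_\Sigma x_o^{-m}\leq|S^m|$.
\end{lemma}
\begin{proof}
If $F\triangle E\Subset U$, then $\Per(E;U)-\Per(F;U)\leq\int_U(1_E-1_F)\dv N$. This gives the first two claims. Next, $\dv(x_o^{-m}N)=m\,x_o^{-m}(1-\theta_o)>0$. Integrating over $B_R(o)\setminus\overline E$ for almost every $R$,
\[
\int_{\Sigma\cap B_R(o)}x_o^{-m}\leq\int_{\partial B_R(o)}x_o^{-m}=|S^m|\tanh^mR.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:top}
If $n=4$, every closed connected orientable surface $S$ embedded in a leaf bounds a compact domain in that leaf.
\end{lemma}
\begin{proof}
Homology is taken with $\mathbb Z_2$ coefficients, and it suffices to show that $S$ is null-homologous in its leaf. Choose balls $B\Subset U\Subset U'$ centered at $o$, with $S\subset B$.

\emph{Step 1: a first integral.} Given a leaf $L$ meeting $\overline U$, take a compact domain $K\subset L$ containing $L\cap\overline{U'}$ in its interior. As there is no holonomy, $K$ has a foliated product neighborhood $K\times(-\epsilon,\epsilon)$, whose last coordinate $\tau$ increases along $N$. We may assume that $\partial K\times(-\epsilon,\epsilon)$ misses $\overline{U'}$. For a bump function $\beta\geq0$ with $\beta(0)>0$, the form $\beta(\tau)d\tau$ extends by zero to a closed form on $U'$. It is a nonnegative multiple of $N^\flat$, and a positive one near $L\cap\overline U$. A finite sum of such forms is nonzero on $\overline U$, and equals $df$ for some function $f$ on $U'$.

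Put $M_t=U\cap f^{-1}(t)$. Its components are open subsets of leaves. Let $\Phi_\tau$ be the flow of $\bn f/|\bn f|^2$, and fix $\epsilon>0$ such that $\Phi_\tau(\overline B)\subset U$ for $|\tau|\leq\epsilon$.

\emph{Step 2: the map $H_2(M_t\cap B)\to H_2(M_t)$ is injective.} Its kernel is the image of $H_3(M_t,M_t\cap B)$. By \cite[VI.7.8]{Bredon}, this group is the space of compactly supported continuous functions $M_t\setminus B\to\mathbb Z_2$. If it were nonzero, $M_t\setminus B$ would have a nonempty compact, relatively open subset. A maximum point of $x_o$ on this subset would be a local maximum of $x_o|_{M_t}$, contradicting strict subharmonicity.

\emph{Step 3: slicing.} Write $S=\partial W$ for a handlebody $W$, and extend the inclusion of $S$ to a smooth map $\psi:W\to B$. Let $h=f\circ\psi$ and $t_0=f(S)$. For each regular value $t\neq t_0$ of $h$, the restriction of $\psi$ to $h^{-1}(t)$ is a $2$-cycle $Z_t$ in $M_t\cap B$. Let $t<t'$ be two such values with $t'-t\leq\epsilon$, and let $\tau\in[t,t']$. The map $p\mapsto\Phi_{\tau-h(p)}(\psi(p))$ sends $h^{-1}[t,t']$ into $M_\tau$. Hence, in $H_2(M_\tau)$,
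\begin{equation}\label{eq:slice}
[\Phi_{\tau-t}Z_t]+[\Phi_{\tau-t'}Z_{t'}]=
\begin{cases}[\Phi_{\tau-t_0}S]&\text{if }t<t_0<t',\\0&\text{otherwise.}\end{cases}
\end{equation}
If $Z_t$ bounds in $M_t$, then by Step 2 it bounds in $M_t\cap B$. So $\Phi_{\tau-t}Z_t$ bounds in $M_\tau$ whenever $|\tau-t|\leq\epsilon$. Now $Z_t$ is empty for $|t|$ large. Applying \eqref{eq:slice} finitely many times, from above and from below, we see that every $Z_t$ bounds in $M_t$. Finally, take $t<t_0<t'$ and $\tau=t_0$ in \eqref{eq:slice}. This shows that $S$ bounds in $M_{t_0}$, and hence in its leaf.
\end{proof}

\begin{lemma}\label{lem:reflect}
Let $\Sigma$ be a leaf of $\cF$ and $\xi\in S^m$. Suppose that, for every open half-space $\Pi^-$ with $\xi\notin\partial_\infty\Pi^-$, all components of $\Sigma\cap\Pi^-$ are bounded. Then $\Sigma$ is a horosphere.
\end{lemma}
\begin{proof}
We show that $N=\bn b_\xi$ along $\Sigma$. If this fails at $q$, choose a unit vector $e\neq-N$ at $q$ with
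\[
\langle e,\bn b_\xi\rangle>0>\langle e,N\rangle .
\]
Let $\Pi$ be the hyperplane through $q$ orthogonal to $e$, and $\Pi^-$ the open half-space into which $e$ points. Then $\xi\notin\partial_\infty\Pi^-$. Let $\rho$ be the reflection in $\Pi$, and put $\tilde N=\rho_*N$, so that $\dv\tilde N=m$. At $q$ we have $\tilde N\neq\pm N$, so $\Sigma$ and $\rho\Sigma$ are transverse there. Thus $E\setminus\rho\overline E$ is a wedge near $q$, and this wedge contains the direction $e$. Let $Z$ be the component of $E\setminus\rho\overline E$ containing the wedge. Since $E$ and $\rho E$ agree on $\Pi$, we have $Z\subset E\cap\Pi^-$.

We claim that $Z$ is bounded. Its boundary contains an open piece of some component $K$ of $\Sigma\cap\Pi^-$. This component is bounded, and it separates $\Pi^-$ into a bounded part $W$ and an unbounded part. Consider a point of $K$ farthest from $\Pi$. There the outer normal of $W$ points away from $\Pi$. By comparison with an equidistant hypersurface, $K$ has positive mean curvature for this normal, which must therefore be $N$. As $K$ is connected, $N$ points out of $W$ everywhere on $K$. Hence $Z\subset W$, proving the claim.

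The hypersurfaces $\Sigma$ and $\rho\Sigma$ are connected, analytic and distinct, so they meet in a set of zero area. Away from this set, $\partial Z$ consists of pieces of $\Sigma$ with outer normal $N$, and pieces of $\rho\Sigma$ with outer normal $-\tilde N$. Therefore
\[
0=\int_Z\dv(N-\tilde N)=\int_{\partial Z}\bigl(1-\langle N,\tilde N\rangle\bigr).
\]
The last integrand is nonnegative, and it is positive on the faces of the wedge near $q$. This is a contradiction.
\end{proof}

\section{Proof of the main Theorem}
We have already noted that (2) implies (1). Theorem \ref{thm:graph} below shows that (1) implies (3), and Theorem \ref{thm:rigid} shows that (3) implies (2).

\begin{theorem}\label{thm:graph}
For $n\geq5$ there is an entire graph in $\HH^n$ with $H=n-1$ which is not a horosphere.
\end{theorem}
\begin{proof}
Put $k=n-3\geq2$, so that $m=k+2$. In the upper half-space $\{(v,y,z)\in\RR\times\RR^{k+1}\times\RR_+\}$, set $|y|=e^s\tanh t$ and $z=e^s/\cosh t$. The metric becomes
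\[
dt^2+\sinh^2t\,g_{S^k}+\cosh^2t\,(ds^2+e^{-2s}dv^2).
\]
Its volume density is $Je^{-s}$, where $J=\sinh^kt\cosh^2t$. For a function $f(t)$ with $|f|<1$, the unit field
\[
N=f\,\partial_t+\frac{\sqrt{1-f^2}}{\cosh t}\,\partial_s
\]
is normal to the level sets of $s-h(t)$, where $h'=-f/(\sqrt{1-f^2}\cosh t)$. The equation $\dv N=m$ reads
\begin{equation}\label{eq:ode}
\frac{(Jf)'}{J}=m+\frac{\sqrt{1-f^2}}{\cosh t}.
\end{equation}
For small $t$, the contraction principle gives a solution of
\[
f(t)=\frac1{J(t)}\int_0^tJ\Bigl(m+\frac{\sqrt{1-f^2}}{\cosh}\Bigr).
\]
It is $C^1$ up to $t=0$, with $f(0)=0$. Extend it to the maximal interval $[0,t_*)$ on which $|f|<1$. The integral equation shows that $f>0$ for $t>0$. If $t_*<\infty$, then $f\to1$ as $t\to t_*$, and \eqref{eq:ode} gives
\[
f'\longrightarrow m-k\coth t_*-2\tanh t_*=(1-\tanh t_*)(2-k\coth t_*)<0 ,
\]
because $k\geq2$. This is impossible for a function approaching $1$ from below. Hence $t_*=\infty$.

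The hypersurface $\Sigma=\{s=h(t)\}$ has $H=m$. It is $C^2$ across $\{t=0\}$, and so it is smooth by elliptic regularity. The Euclidean dilation by $e^\tau$ is an isometry which adds $\tau$ to $s-h(t)$, so $\Sigma$ is an entire graph. It is invariant under translations in $v$, and the only horospheres with this property are the level sets of $z$. But $z=e^{h(t)}/\cosh t$ is not constant on $\Sigma$, since $h$ is decreasing.
\end{proof}

\begin{theorem}\label{thm:rigid}
If $n\in\{3,4\}$, every leaf of $\cF$ is a horosphere.
\end{theorem}
\begin{proof}
A leaf $\Sigma$ is complete, noncompact and strongly stable. For $n=3$ the result is therefore contained in \cite{daS}. Let $n=4$, and write $x=x_o$ and $\theta=\theta_o$.

By Lemma \ref{lem:top}, we may apply Lemma \ref{lem:green} of the Appendix. Thus $\Sigma$ has a Green's function $G$ tending to zero at infinity. With $u=-\log G$, the regular level sets $S_s=\{u=s\}$ are compact and connected. Moreover, for $R\geq2$,
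\begin{equation}\label{eq:key}
\int_{\{1<u<R\}}|\nabla u|^3\leq CR,\qquad
\int_1^R\int_{S_s}\mathcal W\,dA\,ds\leq CR,
\end{equation}
where
\[
\mathcal W=\frac{|\nabla^2G|^2}{|\nabla G|^2}+|\mathring A|^2+1-\theta .
\]

We estimate the diameter $d(s)$ of $S_s$ in the Euclidean metric $\hat g=(1+x)^{-2}g$ of the ball model. Let $\nu$ be a unit normal of $S_s$ in $\Sigma$. As $G$ is harmonic, the mean curvature $h_\nu$ of $S_s$ in $\Sigma$ satisfies $|h_\nu|\leq|\nabla^2G|/|\nabla G|$. The mean curvature of $S_s$ in the direction $N$ is $2-\mathring A(\nu,\nu)$. By the formula for a conformal change, the two components of the Euclidean mean curvature vector $\hat H$ are, up to sign, $1+x$ times
\[
h_\nu-\frac{2\nu(x)}{1+x}\qquad\text{and}\qquad\frac{2\bigl(1+x(1-\theta)\bigr)}{1+x}-\mathring A(\nu,\nu).
\]
By \eqref{eq:lap}, $|\nabla\log x|^2+x^{-2}=1-\theta^2\leq2(1-\theta)$. So both expressions are bounded by $C\sqrt{\mathcal W}$ in absolute value.

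Topping's inequality \cite{Topping} states that a closed connected surface in Euclidean space has diameter at most $C\int|\hat H|\,d\hat A$. Hence
\[
d(s)\leq C\int_{S_s}x^{-1}\sqrt{\mathcal W}\,dA .
\]
By the coarea formula, Lemma \ref{lem:leaf} and \eqref{eq:key},
\[
\int_1^R\int_{S_s}x^{-2}\,dA\,ds\leq\Bigl(\int_\Sigma x^{-3}\Bigr)^{2/3}\Bigl(\int_{\{1<u<R\}}|\nabla u|^3\Bigr)^{1/3}\leq CR^{1/3}.
\]
The Cauchy--Schwarz inequality and \eqref{eq:key} now give $\int_1^Rd(s)\,ds\leq CR^{2/3}$. So there are regular values $s_j\to\infty$ with $d(s_j)\to0$. The surfaces $S_{s_j}$ leave every compact subset of $\HH^4$. After passing to a subsequence, they converge in the closed ball to a point $\xi\in S^3$.

Let $\Pi^-$ be an open half-space with $\xi\notin\partial_\infty\Pi^-$, and let $K$ be a component of $\Sigma\cap\Pi^-$. For large $j$, the set $K$ misses $S_{s_j}$ and meets $\{u<s_j\}$. It is then contained in the bounded set $\{u<s_j\}$. By Lemma \ref{lem:reflect}, $\Sigma$ is a horosphere.
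\end{proof}

\section{Minimizers with prescribed ideal boundary}
We now prove Theorem \ref{thm:plateau}. Take $o\in\cC$. Outside $\cC$, let $e_0$ be the gradient of the distance $d_\cC$ to $\cC$. The hull lies behind the hyperplane orthogonal to $e_0$ at the nearest point. So the formula for the angle of parallelism gives
\begin{equation}\label{eq:angle}
\langle e_0,\bn b_\xi\rangle\geq\tanh d_\cC\qquad\text{for all }\xi\in\Lambda .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:plateau}\textup{(a)}]
\emph{Step 1: the barriers.} For each integer $j\geq0$, choose an $e^{-j}$-dense subset $\Lambda_j\subset\Lambda$ with at most $Ce^{\delta j}$ points, where $\delta<\sigma$. Attach to each point of $\Lambda_j$ the weight $\frac19e^{j-T}$. List all these points and weights as $(\xi_i,\lambda_i)$. Then $\sum_i\lambda_i^{-\sigma}<\infty$. Define
\[
K=\bigcup_i\{\lambda_ix_{\xi_i}<1\},\qquad\Psi=\sum_i(\lambda_ix_{\xi_i})^{-\sigma}.
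\]
By \eqref{eq:xxi}, $K$ is a locally finite union of horoballs, the function $\Psi$ is smooth, and $\Psi\to0$ at every ideal point outside $\Lambda$. Clearly $K\subset\{\Psi>1\}$.

We check that $\cC_T\subset K$. Let $p\in\cC\setminus\{o\}$, with $j\leq r(p)<j+1$. Some point of $\Lambda$ lies on or beyond the hyperplane through $p$ orthogonal to the segment $op$. Its angle $\phi$ from $p$ satisfies $\cos\phi\geq\tanh r$, so that $\phi\leq2e^{-r}$. Thus some $\xi\in\Lambda_j$ makes an angle at most $3e^{-j}$ with $p$, and \eqref{eq:xxi} gives $x_\xi(p)\leq8e^{-j}$. The same bound is trivial for $p=o$. Since $b_\xi$ is $1$-Lipschitz, the corresponding horoball contains the closed ball of radius $T$ about $p$.

By \eqref{eq:angle}, $\bn\Psi\neq0$ outside $\cC$. Let $X=-\bn\Psi/|\bn\Psi|$ there. As $\Psi$ is constant on its level sets, which have mean curvature $\dv X$, we have
\[
(m-\dv X)|\bn\Psi|=L_X\Psi\leq0
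\]
by \eqref{eq:power}. Hence $\dv X\geq m$.

\emph{Step 2: an obstacle problem.} Let $\gamma_i\subset\cC$ be the unit speed ray from $o$ to $\xi_i$. For $\tau\in\mathbb N$, let $K_\tau$ be the union of the balls with center $\gamma_i(\tau)$ and radius $\tau-\log\lambda_i$, over the finitely many $i$ for which this radius is positive. The sets $K_\tau$ increase to $K$.

We minimize $\cA(F)=\Per(F)-m|F|$ among bounded sets $F\supset K_\tau$. Since $\dv\bn r>m$, Lemma \ref{lem:calib}(1) allows us to restrict to subsets of a fixed ball. So minimizers exist, and we let $E_\tau$ be one of least volume. The inequality
\[
\cA(F\cap F')+\cA(F\cup F')\leq\cA(F)+\cA(F')
\]
shows that, up to null sets, $E_\tau$ is contained in every minimizer and $E_\tau\subset E_{\tau+1}$. By Step 1 and Lemma \ref{lem:calib}(1), $E_\tau\subset\{\Psi\geq1\}$. Thus $E=\bigcup_\tau E_\tau$ satisfies
\begin{equation}\label{eq:sandwich}
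K\subset E\subset\{\Psi\geq1\}.
\end{equation}
In particular $\cC_T\subset E$ and $\partial_\infty E=\Lambda$.

\emph{Step 3: $E$ is minimizing.} Comparing $E_\tau$ with $E_\tau\cup U$, for balls $U$, gives locally uniform perimeter bounds. So $E$ has locally finite perimeter. Let $F\triangle E\Subset U$, where $U$ is a ball of generic radius. The set $K\setminus F$ is relatively compact in $U$, and so it meets only finitely many of the horoballs. We add these to $F$ one at a time. By Lemma \ref{lem:calib}(2), applied with the fields $\bn b_{\xi_i}$, this does not increase $\cA(F;U)$. We may therefore assume that $F\supset K$. Comparing $E_\tau$ with $(F\cap U)\cup(E_\tau\setminus U)$, we get
\[
\cA(E_\tau;U)\leq\cA(F;U)+\mathcal H^m\bigl(\partial U\cap(E\setminus E_\tau)\bigr).
\]
The last term tends to zero, and lower semicontinuity gives $\cA(E;U)\leq\cA(F;U)$.

\emph{Step 4: reflection.} Let $\Pi$ be a hyperplane bounding half-spaces $\Pi^\pm$, with $\cC\subset\Pi^+$, and let $\rho$ be the reflection in $\Pi$. The polarization of a set $F$ is
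\[
F^\Pi=\bigl((F\cup\rho F)\cap\Pi^+\bigr)\cup\bigl(F\cap\rho F\cap\Pi^-\bigr).
\]
It preserves inclusions and volume, and does not increase perimeter. Indeed, the corresponding operation on Lipschitz functions preserves $\int|\bn u|$, and the claim follows by approximation. The balls forming $K_\tau$ are centered in $\Pi^+$, so $K_\tau^\Pi=K_\tau$. Hence $E_\tau^\Pi$ is a minimizer with the same volume as $E_\tau$, and must equal $E_\tau$. It follows that $\rho(E\cap\Pi^-)\subset E$ up to a null set.

Replace $E$ by its set of points of density one. Applying the last inclusion to perpendicular bisectors, we obtain the following property:
\[
\text{if $q\in E$ and $d(q',c)\leq d(q,c)$ for all $c\in\cC$, then $q'\in E$.}
\]
By \eqref{eq:angle}, near any point outside $\cC$ this applies to all short displacements $q\to q'$ whose direction lies in a fixed open cone around $-e_0$. So $E$ is locally the subgraph of a Lipschitz function. This function is a weak solution of a uniformly elliptic equation, and it is smooth by the De Giorgi--Nash and Schauder theories. Thus, after modifying $E$ on a null set, $E$ is open and $\Sigma=\partial E$ is smooth. The cone property also gives $\langle N,e_0\rangle>0$ on $\Sigma$.

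\emph{Step 5: topology.} The rays normal to $\cC$, which are the flow lines of $e_0$, correspond bijectively to their endpoints in $S^m\setminus\Lambda$. Indeed, the ray ending at $\zeta$ starts at the unique minimum point of $b_\zeta$ on $\cC$. By \eqref{eq:sandwich}, each ray starts in $E$ and eventually leaves it. By Step 4 it crosses $\Sigma$ exactly once. This defines a continuous bijection $\Sigma\to S^m\setminus\Lambda$, which is a homeomorphism by invariance of domain.

Finally, $\Lambda$ is nowhere dense. So every half-space whose ideal boundary is a neighborhood of a point of $\Lambda$ meets both $E$ and its complement. Hence the ideal boundary of $\Sigma$ is all of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plateau}\textup{(b)}]
Let $\Sigma=\partial E$. It is noncompact, and its ideal boundary lies in $\Lambda$. Fix $q\in\Sigma$ and a unit vector $e$ at $q$ with $\langle e,\bn b_\xi\rangle>0$ for all $\xi\in\Lambda$.

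We use Alexandrov reflection, as in \cite{dCL}. For $\tau\geq0$, let $\Pi_\tau$ be the hyperplane orthogonal to the geodesic $\exp_q(\tau e)$ at time $\tau$. The part of $\overline E$ on or beyond $\Pi_\tau$ is compact, and it is empty for large $\tau$. As $\tau$ decreases, the reflection of this part stays in $\overline E$, unless the maximum principle forces $\Sigma$ to be symmetric about some $\Pi_\tau$. This cannot happen, because the ideal boundary of $\Sigma$ lies strictly on one side. Reaching $\tau=0$, we obtain $\langle N,e\rangle\geq0$ at $q$.

Define $\alpha\in(0,\pi/2)$ by $\cos\alpha=\tanh T$. By \eqref{eq:angle}, each $\bn b_\xi$ with $\xi\in\Lambda$ makes an angle at most $\alpha$ with $e_0$. So the argument above applies to every $e$ making an angle less than $\pi/2-\alpha$ with $e_0$. It follows that $N$ makes an angle at most $\alpha$ with $e_0$. Hence
\[
1+\theta_\xi\geq1+\cos2\alpha=2\tanh^2T\qquad\text{on $\Sigma$, for all }\xi\in\Lambda .
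\]
Put $s=m/(2\tanh^2T)-1>0$. By \eqref{eq:power}, each $x_\xi^{-s}$ with $\xi\in\Lambda$ is subharmonic on $\Sigma$.

Suppose that $\dim_{\mathcal H}\Lambda>s$. By Frostman's lemma, there are $\delta\in(s,2s)$ and a probability measure $\mu$ on $\Lambda$ such that every ball of radius $\varrho$ has measure at most $C\varrho^\delta$. By \eqref{eq:xxi}, $x_\xi\geq c\,e^r(e^{-r}+\phi)^2$. Therefore
\[
0<\int x_\xi^{-s}\,d\mu(\xi)\leq Ce^{-sr}\int(e^{-r}+\phi)^{-2s}\,d\mu(\xi)\leq Ce^{(s-\delta)r}.
\]
This is a positive subharmonic function on $\Sigma$ which tends to zero at infinity, contradicting the maximum principle.
\end{proof}

\appendix
\section{Technical computations}
Here we prove the estimate used in Theorem \ref{thm:rigid}. As before, $x=x_o$ and $\theta=\theta_o$.

\begin{lemma}\label{lem:green}
Let $\Sigma\subset\HH^4$ be a connected, properly embedded, strongly stable hypersurface with $H=3$. Suppose that every closed connected orientable surface embedded in $\Sigma$ bounds a compact domain. Then $\Sigma$ has a positive Green's function $G$ which tends to zero at infinity. Its regular level sets are compact and connected, and \eqref{eq:key} holds.
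\end{lemma}
\begin{proof}
\emph{Step 1: the Green's function.} By \eqref{eq:lap} we have $|\nabla\log x|^2\leq2(1-\theta)$, and so
\[
-\Delta x^{-1/4}=\tfrac14x^{-1/4}\bigl(3(1-\theta)-\tfrac54|\nabla\log x|^2\bigr)\geq\tfrac18(1-\theta)x^{-1/4}.
\]
This positive supersolution gives the Hardy inequality
\begin{equation}\label{eq:hardy}
\int_\Sigma(1-\theta)f^2\leq8\int_\Sigma|\nabla f|^2\qquad\text{for all }f\in C_c^\infty(\Sigma).
\end{equation}
It also shows that the minimal Green's function $G$ exists, and that $G\leq Cx^{-1/4}$ outside a neighborhood of the pole. By properness, $G\to0$ at infinity.

Each component of a regular level set bounds a compact domain. By the maximum principle, this domain contains the pole. If there were two components, the symmetric difference of the two domains would miss the pole and have its boundary in the level set. Then $G$ would be constant on an open set, which is impossible. So the regular level sets are connected.

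The second fundamental form of $\Sigma$ is bounded. Otherwise, point-picking and rescaling would give a nonflat complete two-sided stable minimal hypersurface in $\RR^4$, contradicting \cite{CL}; see \cite[Section 2.4]{Wang2} for details. Put $u=-\log G$ and $w=|\nabla G|$. The Cheng--Yau estimate \cite{CY} gives $|\nabla u|\leq C$ on $\{u\geq0\}$. Since $\int_{S_s}w=1$, we get
\begin{equation}\label{eq:apriori}
\int_{S_s}|\nabla u|^2\leq C\int_{S_s}|\nabla u|=Ce^s\qquad(s\geq0).
\end{equation}

\emph{Step 2: the Bochner inequality.} By the Gauss equation, $\Sigma$ has scalar curvature $-|\mathring A|^2$. Let $\kappa$ be the Gauss curvature of the level sets. Their traced Gauss equation reads
\[
2\operatorname{Ric}(\nabla G,\nabla G)=2|\nabla w|^2-|\nabla^2G|^2-w^2(|\mathring A|^2+2\kappa).
\]
Combining it with the Bochner formula, we obtain, as in \cite{Stern},
\begin{equation}\label{eq:stern}
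\Delta w\geq\frac{|\nabla^2G|^2-|\nabla w|^2+\operatorname{Ric}(\nabla G,\nabla G)}{w}
=\frac w2\Bigl(\frac{|\nabla^2G|^2}{w^2}-|\mathring A|^2-2\kappa\Bigr).
\end{equation}
This holds in the sense of distributions away from the pole. To see this, apply the Bochner formula to $\sqrt{w^2+\epsilon}$ and let $\epsilon\to0$, using monotone convergence for the nonnegative term $|\nabla^2G|^2-|\nabla w|^2$. The critical set of $G$ has measure zero. We also have the Kato inequality $|\nabla^2G|^2\geq\frac32|\nabla w|^2$. In particular, $|\nabla^2G|^2/w$ is locally integrable and $\sqrt w\in H^1_{\rm loc}$.

\emph{Step 3: the weight.} Given $R\geq2$, choose a smooth function $\alpha(s)$ with $|\alpha'|\leq\frac18$, equal to $1$ for $s\leq R$, and decreasing to the constant value $-\frac12$ for $s\geq R+20$. Define $\chi$ by $\chi(0)=1$ and $\chi'/\chi=\alpha-1$. Then $\chi=1$ on $[0,R]$ and $\int_0^\infty\chi\leq CR$. For large $s$, the function $\chi$ is a multiple of $e^{-3s/2}$.

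Let $0\leq\zeta\leq1$ be a cutoff supported in $[0,R'+1]$ and equal to $1$ on $[1,R']$, with uniformly bounded first and second derivatives. Regard $\alpha$, $\chi$ and $\zeta$ as functions of $u$, and put $\eta^2=\zeta^2e^u\chi$. For a function $Q$, write
\[
[Q]=\int_\Sigma Q\,w\eta^2=\int_0^\infty\zeta^2\chi\int_{S_s}Q\,dA\,ds .
\]
Below, every term containing a derivative of $\zeta$ is bounded by a constant times the integral of $\chi\int_{S_s}|\nabla u|^2$ over $[0,1]\cup[R',R'+1]$. By \eqref{eq:apriori}, such terms are $O(1)$, uniformly in $R$, once $R'$ is large enough. Set
\[
I=\bigl[|\nabla^2G|^2/w^2\bigr],\qquad M=\bigl[|\nabla\log w|^2\bigr],\qquad P=\int_\Sigma w\,\Delta\eta^2,\qquad D=\int_\Sigma|\nabla(\sqrt w\,\eta)|^2 .
\]
Since $\Delta u=|\nabla u|^2$, direct computation gives
\begin{align}
P&=\bigl[(\alpha^2+\alpha+\alpha')|\nabla u|^2\bigr]+O(1),\label{eq:P}\\
D&=\tfrac14M-\tfrac12P+\tfrac14\bigl[\alpha^2|\nabla u|^2\bigr]+O(1).\label{eq:D}
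\end{align}
Integrating the divergence of $(\alpha+1)w\eta^2\nabla u$ gives
\[
\bigl[(\alpha+1)\langle\nabla\log w,\nabla u\rangle\bigr]=-\bigl[((\alpha+1)^2+\alpha')|\nabla u|^2\bigr]+O(1).
\]
Expanding $[\,|\nabla\log w+(\alpha+1)\nabla u|^2]\geq0$, we deduce that
\begin{equation}\label{eq:M}
M\geq\bigl[((\alpha+1)^2+2\alpha')|\nabla u|^2\bigr]+O(1).
\end{equation}

\emph{Step 4: conclusion.} Testing \eqref{eq:stab} and \eqref{eq:hardy} with $\sqrt w\,\eta$ gives
\begin{equation}\label{eq:test}
[\,|\mathring A|^2]\leq D,\qquad[1-\theta]\leq8D .
\end{equation}
The level sets are connected, so $\int_{S_s}\kappa\leq4\pi$ by the Gauss--Bonnet theorem. Multiplying \eqref{eq:stern} by $\eta^2$ and integrating, we obtain $\frac12I\leq P+\frac12D+CR$. By \eqref{eq:P} and \eqref{eq:D}, this becomes
\begin{equation}\label{eq:final}
\tfrac12I-\tfrac18M\leq\Bigl[\bigl(\tfrac34(\alpha^2+\alpha+\alpha')+\tfrac18\alpha^2\bigr)|\nabla u|^2\Bigr]+CR .
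\end{equation}
By the Kato inequality, the left side is at least $\frac58M$. Inserting \eqref{eq:M}, we find
\[
\Bigl[\bigl(\tfrac18(5+4\alpha-2\alpha^2)+\tfrac12\alpha'\bigr)|\nabla u|^2\Bigr]\leq CR .
\]
For $-\frac12\leq\alpha\leq1$ and $|\alpha'|\leq\frac18$, the coefficient is at least $\frac14$. Hence $[\,|\nabla u|^2]\leq CR$.

The left side of \eqref{eq:final} is also at least $\frac5{12}I$. So $I$ and $M$ are at most $CR$, and by \eqref{eq:P} and \eqref{eq:D} the same is true of $D$. Together with \eqref{eq:test}, and since $\zeta^2\chi=1$ on $[1,R]$, these bounds give \eqref{eq:key}.
\end{proof}

\end{document}
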